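\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\AA{\mathbb A}
\def\Gm{\mathbb G_m}
\def\O{\mathcal O}
\def\V{\mathcal V}
\def\LL{\mathcal L}
\def\vol{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[A Hodge index inequality for curves]{A Hodge index inequality for curves on varieties of arbitrary dimension}
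\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degree of the normal bundle of a curve on a complex projective variety in terms of the degrees of the subvarieties through the curve.
On a surface this is the Hodge index theorem, and in every dimension it is an equality for complete intersections of multiples of a polarization.
The polarization is only assumed to be ample.
We deduce Halphen-type genus bounds on all polarized manifolds, among them the optimal bound $2g-2\le K_XC+d(d+n-2)$ for a curve of degree $d$ on an $n$-fold, and extension theorems for morphisms defined on curves of arbitrary codimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The numerical study of curves on a surface starts from the following fact.

\begin{theorem}[Hodge index theorem]\label{hodge}
Let $C$ be a smooth curve on a smooth projective surface $X$ and $L$ an ample divisor. Then $\deg N_{C/X}\le (LC)^2/L^2$.
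\end{theorem}

Enokizono \cite{Eno} combines this inequality with the integral Zariski decomposition to prove Reider-type theorems and extension theorems for curves on normal surfaces.
On an $n$-fold, the obvious candidate for a generalization is
$\deg N_{C/X}\le (n-1)((LC)^n/L^n)^{1/(n-1)}$.
It fails already for a conic in $\PP^3$, because the conic lies on a surface of small degree.
Our main theorem says that subvarieties of small degree are the only obstruction, and measures their effect exactly (for singular curves and singular varieties, see Theorem~\ref{main}).

\begin{theorem}[Hodge index inequality for curves]\label{Intromain}
Let $C$ be a smooth curve on a smooth complex projective $n$-fold $X$ and $L$ an ample divisor.
Let $s_1,\ldots,s_{n-1}$ be positive real numbers such that
$$
(LC)^{r+1}\le s_1\cdots s_r\,(L^{r+1}Z)
$$
for every $r\ge1$ and every subvariety $Z\supset C$ of dimension $r+1$. Then
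$$
\deg N_{C/X}\le s_1+\cdots+s_{n-1}.
$$
\end{theorem}

No positivity or stability of $N_{C/X}$ is assumed, $L$ need not have a section, and there is no error term depending on $X$.
Taking all the $s_i$ equal, we see that if the slope $\mu=\deg N_{C/X}/(n-1)$ is positive, then $\mu^r(L^{r+1}Z)\le (LC)^{r+1}$ for some $Z\supsetneq C$.
We give two kinds of applications.

\subsection{Halphen-type theorem}
Halphen's theorem \cite{GP} bounds the genus of a space curve in terms of its degree and the least degree of a surface containing it.
The following is a version for all polarized manifolds.

\begin{theorem}[Halphen-type theorem]\label{Introhal}
Let $L$ be an ample divisor on a smooth complex projective $n$-fold $X$, and $C\subset X$ an integral curve of geometric genus $g$ and degree $d=LC$.
Put $\delta_1:=d$. For $2\le i\le n$, let $\delta_i>0$ be a lower bound for the degrees $L^iZ$ of the $i$-dimensional subvarieties $Z\supset C$. Then
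$$
2g-2\le K_XC+d\left(\frac{\delta_1}{\delta_2}+\frac{\delta_2}{\delta_3}+\cdots+\frac{\delta_{n-1}}{\delta_n}\right).
$$
In particular, we always have
$$
2g-2\le K_XC+d(d+n-2).
$$
If $C$ is Gorenstein, then $g$ may be replaced by the arithmetic genus.
\end{theorem}

The first bound is attained on every $(X,L)$, by complete intersections of any multidegree (Proposition~\ref{ci}).
The second is attained by plane curves in $\PP^n$.

For curves in $\PP^n$, bounds under such flag conditions were obtained by Chiantini, Ciliberto and Di Gennaro \cite{CCD} when $\delta_1\gg\delta_2\gg\cdots$.
On threefolds of Picard number one, bounds of this kind follow from the Bayer--Macr\`i--Toda inequality \cite{BMT} when it is available, see \cite{MS}.
Without that inequality, Liu \cite{Liu} found the optimal quadratic term for $d\gg0$ (see also \cite{DRS}), and Li, Liu, Perry and Zhao \cite{LLPZ} proved the Castelnuovo bound conjecture up to an explicit constant.
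The results of \cite{Liu} and \cite{LLPZ} cover all $1$-dimensional subschemes, whereas we treat only integral curves.
On the other hand, Theorem~\ref{Introhal} has no restriction on the dimension, the Picard number or the degree.

\subsection{Extension theorems}
Serrano's theorem \cite{Ser}, generalized to normal surfaces in \cite{Eno}, extends a pencil of small degree from a curve of large self-intersection to the ambient surface.
In higher codimension, gonality bounds were given by Lazarsfeld \cite{Laz} for complete intersections in $\PP^n$ and by Paoletti \cite{Pao} for space curves.
Applying the main theorem to the graph of a morphism, we obtain a statement for all curves.

\begin{theorem}[Extension theorem I]\label{extI}
Let $X$, $L$, $C$ and $d$ be as in Theorem~\ref{Introhal}.
Let $\varphi$ be a morphism of degree $k$ from the normalization of $C$ onto a smooth curve $B$, and $R_\varphi$ the degree of its ramification divisor.

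\smallskip\noindent
$(1)$ We have $R_\varphi-K_XC<(2k+n)d$.

\smallskip\noindent
$(2)$ Let $0<e\le d$ be a real number with
$$
R_\varphi-K_XC\ge\left(\frac{2k}{e}+\frac{9e}{8}+n-1\right)d.
$$
Then the graph of $\varphi$ lies on a surface $S\subset X\times B$, generically finite over its image in $X$, such that the fibers of $S\to B$ have $L$-degree less than $e$.
\end{theorem}

Part (1) is a Castelnuovo--Severi inequality, and $2k+n$ cannot be lowered below $2k+n-1$ for $n\ge3$ (Example~\ref{quadric}).
For complete intersections, the morphism extends to $X$ itself.

\begin{theorem}[Extension theorem II]\label{extII}
Let $X$ and $L$ be as above, and let $C$ be a smooth complete intersection of members of $|a_1L|,\ldots,|a_{n-1}L|$, where $1\le a_1\le\cdots\le a_{n-1}$.
Then any morphism $\varphi\colon C\to\PP^1$ of degree $0<k\le a_1(LC)/8$ is the restriction of a rational map $X\dashrightarrow\PP^1$ defined by a pencil whose members $M$ satisfy $MC<5k$.
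\end{theorem}

\subsection{Structure of the paper}
Section 2 lists our conventions.
Section 3 contains the proof of the main theorem.
We make $C$ a log canonical center by cutting down larger centers, as in the work of Angehrn--Siu \cite{AS}, Kawamata \cite{Kaw97} and Helmke \cite{Hel}, and then apply subadjunction.
To lose nothing in the process, we replace single divisors by all divisors of basis type in the sense of Fujita--Odaka \cite{FO}, on all the successive centers at once, and we degenerate $X$ after each cut.
The resulting coefficients are estimated at a general point of the final degeneration.
Bases adapted to two filtrations are used as in Abban--Zhuang \cite{AZ}, and the link between basis type divisors and slopes over a curve is in the spirit of Codogni--Patakfalvi \cite{CP}.
The Halphen-type theorem is deduced in Section 4 and the extension theorems in Section 5.
Section 6 gives examples.
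Appendix A proves the facts on degenerations that we need, which are variants of results of Li--Xu \cite{LiXu} and Li--Wang--Xu \cite{LWX}.

\section{Notations}

\begin{itemize}
\item
The base field is $\C$. Varieties, subvarieties and curves are integral, and $n\ge2$.

\item
For a projective curve $C$, we denote by $\widetilde C$ its normalization, by $g(C)$ its geometric genus, and by $\mathfrak c$ the conductor, regarded as an effective divisor on $\widetilde C$.
We have $\deg\mathfrak c\ge p_a(C)-g(C)$, and $\deg\mathfrak c=2(p_a(C)-g(C))$ if $C$ is Gorenstein.

\item
If $C\subset X$ and $K_X$ is $\Q$-Cartier, the {\em normal degree} of $C$ is
$$
\nu(C):=2g(C)-2+\deg\mathfrak c-K_XC.
$$
It equals $\deg N_{C/X}$ if $X$ is smooth and $C$ is a local complete intersection.

\item
For a projective variety $Z\supset C$ of dimension $r+1\ge2$, we put
$$
\vol_Z(C):=\inf_L\left(\frac{(LC)^{r+1}}{L^{r+1}}\right)^{1/r},
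$$
where $L$ runs through the ample line bundles on $Z$.
This is the volume of curve classes studied by Lehmann and Xiao \cite{LX}.
By continuity, nef and big $\Q$-divisors may also be used.

\item
We follow \cite{KM} for singularities of pairs, and use the same terms for localizations of varieties.
The log discrepancy of a valuation $v$ is $A(v)$.
An {\em lc place} of an lc divisor $D$ is a divisorial valuation with $v(D)=A(v)$.
On a klt local scheme, an lc pair which is not klt has an lc center contained in all the others \cite[Proposition~1.5]{Kaw97}.

\item
Let $v$ be a $\Z$-valued valuation which is non-negative on a domain $S$.
We write $\mathfrak a_m(v):=\{f\in S\mid v(f)\ge m\}$ and $\gr_vS:=\bigoplus_{m}\mathfrak a_m(v)/\mathfrak a_{m+1}(v)$.
The initial form of $f$ is $\ini_vf$, and for $D=\sum c_i\dv(f_i)$ we put $\ini_vD:=\sum c_i\dv(\ini_vf_i)$.

\item
We call $v$ {\em special} if $\bigoplus_{m\ge0}\mathfrak a_m(v)$ is a finitely generated $S$-algebra and $\Spec\gr_vS$ is klt.
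The trivial valuation on a klt ring is special.

\item
Let $W$ be a $\rho$-dimensional space of functions over some subfield.
A {\em basis type divisor} of $W$ is $\frac1\rho\sum_i\dv(\sigma_i)$, where $\sigma_1,\ldots,\sigma_\rho$ is a basis.
It is {\em homogeneous} if $W$ is graded and all the $\sigma_i$ are homogeneous.
A basis is {\em adapted} to a filtration if each step is spanned by part of it.
Any two filtrations have a common adapted basis, and the bases adapted to a valuation $v$ are those which maximize $\sum_iv(\sigma_i)$.
\end{itemize}

\section{Hodge index inequality for curves}

The goal of this section is the following theorem, which contains Theorem~\ref{Intromain}.

\begin{theorem}[Hodge index inequality for curves]\label{main}
Let $X$ be a normal projective $n$-fold with $K_X$ $\Q$-Cartier, and $C\subset X$ a curve at whose generic point $X$ is klt.
Let $s_1,\ldots,s_{n-1}$ be positive real numbers such that
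\begin{equation}\label{hyp}
\vol_Z(C)^r\le s_1\cdots s_r
\end{equation}
for every $r\ge1$ and every subvariety $Z\supset C$ of dimension $r+1$.
Then $\nu(C)\le s_1+\cdots+s_{n-1}$.
\end{theorem}

After increasing the $s_i$ slightly, we may assume that they are rational and that \eqref{hyp} is always strict. Put $s:=s_1+\cdots+s_{n-1}$.

\subsection{Linear series over a rational function field}

Let $\eta$ be the generic point of $C$ and $R:=\O_{X,\eta}$.
A general pencil of very ample divisors defines a morphism $\pi\colon U\to\PP^1$ on an open set $U\supset C$, whose restriction to $C$ is finite, say of degree $N$.
Thus $R$ contains $K:=\C(\PP^1)$, and its residue field $\kappa:=\C(C)$ has degree $N$ over $K$.

Let $Z\supset C$ be a subvariety of dimension $r+1\ge2$ and $\LL_Z$ a very ample line bundle on $Z$.
Let $\V_Z$ be the subsheaf of $\pi_*(\LL_Z|_{Z\cap U})$ generated by $H^0(Z,\LL_Z)$.
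It is a globally generated vector bundle on $\PP^1$.
We denote its rank by $\rho_Z$ and its slope by $\mu_Z$.
Fixing a generator of $\LL_Z$ at $\eta$, we regard the generic fiber $V_Z$ of $\V_Z$ as a $K$-subspace of $\O_{Z,\eta}$. Put
$$
m_Z:=\frac{r}{r+1}\left(\frac{r!\,s_1\cdots s_r\,\rho_Z}{N}\right)^{1/r}-s.
$$

\begin{lemma}\label{choice}
We can choose $\LL_Z$ so that $V_Z$ contains a non-zero element vanishing at $\eta$ and
$$
\LL_ZC-N\mu_Z\le m_Z.
$$
\end{lemma}

\begin{proof}
Write $P:=s_1\cdots s_r$, and take an ample line bundle $L$ on $Z$ with $(LC)^{r+1}<P\,L^{r+1}$.
Let $\LL_Z:=qL$ with $q\gg0$. The first condition is then clear.
Put $h:=h^0(Z,\LL_Z)$ and $t:=\rho_Z/N$.
Since $h\le h^0(\V_Z)=\rho_Z(\mu_Z+1)$, we have $N\mu_Z\ge h/t-N$.
The inequality of arithmetic and geometric means gives
\begin{align*}
m_Z+N\mu_Z+s+N&\ge r\cdot\frac{(r!\,Pt)^{1/r}}{r+1}+\frac ht\\
&\ge\bigl((r+1)!\,Ph\bigr)^{1/(r+1)}=q\,(P\,L^{r+1})^{1/(r+1)}+o(q).
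\end{align*}
The last expression exceeds $q(LC)+s+N$ for $q\gg0$.
\end{proof}

We fix such an $\LL_Z$ for every $Z$.

\subsection{Degeneration to a cone}

\begin{proposition}\label{cone}
There exist subvarieties $X=Z_1\supsetneq\cdots\supsetneq Z_p\supsetneq C$, rational numbers $\lambda_j\ge0$, $K$-subspaces $\widetilde V_j\subset R$ mapping isomorphically onto $V_{Z_j}$, and a special valuation $v$ on $R$ with center $C$, such that $G:=\gr_vR$ and $W_j:=\gr_v\widetilde V_j\subset G$ satisfy the following.

\smallskip\noindent
$(\mathrm i)$ $v(f)<v(I_{Z_j})$ for all non-zero $f\in\widetilde V_j$, where $I_{Z_j}\subset R$ is the ideal of $Z_j$.

\smallskip\noindent
$(\mathrm{ii})$ There are graded subrings $G=B_1\supset\cdots\supset B_p\supset G_0$ with $W_j\subset B_j$ and $\trdeg_\C B_j\le\dim Z_j$.

\smallskip\noindent
$(\mathrm{iii})$ $(\Spec G,\sum_j\lambda_jD_j)$ is lc for all homogeneous basis type divisors $D_j$ of the $K$-spaces $W_j$.

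\smallskip\noindent
$(\mathrm{iv})$ $\sum_j\lambda_jd_j=A(v)$, where $d_j$ is the mean degree of a homogeneous basis of $W_j$.
\end{proposition}

\begin{proof}
We consider data satisfying (i)--(iv) in which the center $Z$ of $v$ is any subvariety with $C\subset Z\subsetneq Z_p$.
We start with $p=0$, the trivial valuation and $Z=X$.
It suffices to show that if $Z\ne C$, then there are such data with a strictly smaller center.

We have $G_0=\O_{Z,\eta}$.
We identify $Z$ with the zero locus of $G_{>0}$ in $\Spec G$, and call $\eta\in Z$ the vertex.
A homogeneous divisor which is lc at the vertex is lc everywhere.
Put $Z_{p+1}:=Z$ and $B_{p+1}:=G_0$, and let $\widetilde V_{p+1}$ be any lift of $V_Z$.
Then $v$ vanishes on $\widetilde V_{p+1}\setminus\{0\}$, so that $W_{p+1}=V_Z\subset G_0$, $d_{p+1}=0$, and (i) holds for $j=p+1$.

For homogeneous basis type divisors $D_1,\ldots,D_{p+1}$, consider the lc threshold of $D_{p+1}$ with respect to $(\Spec G,\sum_{j\le p}\lambda_jD_j)$ at the vertex.
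The bases form a family of finite type over $K$, so this threshold takes only finitely many values.
It is finite for some choice by Lemma~\ref{choice}.
Let $\lambda_{p+1}\ge0$ be its minimum, and let $D=\sum_{j\le p+1}\lambda_jD_j$ be a divisor for which the minimum is attained.
Then $D$ has an lc center through the vertex inside $\Supp D_{p+1}$, and $\Supp D_{p+1}$ does not contain $Z$.
If $p>0$, then $Z$ is also an lc center of $D$.
Indeed, the valuation defined by the grading of $G$ has log discrepancy $A(v)$ by Lemma~\ref{residue}~(1), and it is an lc place by (iv).
Hence the minimal lc center $Z'$ of $D$ at the vertex satisfies $C\subset Z'\subsetneq Z$.

By Lemma~\ref{special}, $D$ has a special lc place $v'$ with center $Z'$.
It is $\Gm$-invariant, since it is monomial on an equivariant log resolution of $D$.
So $G':=\gr_{v'}G$ is bigraded, and so are $W_j':=\gr_{v'}W_j$ and $B_j':=\gr_{v'}B_j$.
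Any bihomogeneous bases of the $W_j'$ lift to homogeneous bases of the $W_j$ adapted to $v'$.
The resulting divisor $D'$ is lc by the choice of $\lambda_{p+1}$, and $v'(D')\ge v'(D)=A(v')$.
Therefore
\begin{equation}\label{place}
v'(D')=A(v'),
\end{equation}
and $(\Spec G',\ini_{v'}D')$ is lc by Lemma~\ref{special}.

For $M\gg0$, Lemma~\ref{compose} gives a special valuation $v_M$ on $R$ whose graded ring is $G'$, where bidegree $(m,m')$ becomes degree $Mm+m'$. Its center is $Z'$.
We apply the lemma to a finite set consisting of generators of the $I_{Z_j}$ and of lifts to $\widetilde V_j$ of bihomogeneous bases of the $W_j'$.
For $M\gg0$ we obtain $\gr_{v_M}\widetilde V_j=W_j'$ and (i), and the homogeneous elements of $W'_j$ are bihomogeneous.
This proves (iii).
Condition (iv) follows from (iv) for $v$, from \eqref{place} and from $A(v_M)=MA(v)+A(v')$.
Finally, algebraically independent initial forms lift to algebraically independent elements, so the rings $B_j'$ satisfy (ii).
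\end{proof}

We fix these data, and write $\LL_j,\V_j,\rho_j,\mu_j,m_j$ for the objects attached to $Z_j$ and $r_j:=\dim Z_j-1$.
Note that $G_0=\kappa$.
Dividing $v$ by an integer, we may assume that $v=\ord_E$ for a prime divisor $E$ over $X$.

\subsection{The estimate at a general point}

\begin{proposition}\label{upper}
We have $\sum_j\lambda_jm_j\le s$.
\end{proposition}

\begin{proof}
The cone $\Spec G$ is a klt variety of dimension $n-1$ over $\kappa$.
It is geometrically integral, since it is normal and its vertex is a $\kappa$-point.
Its base $\Proj G$, with the orbifold boundary, is a klt log Fano pair \cite[Proposition~42]{Kol04}, and hence is rationally connected \cite{Zha}.
Since $\kappa$ is the function field of a complex curve, the $\kappa$-points of $\Proj G$ are Zariski dense by \cite{GHS} and \cite[IV.6.10]{Kol96}.
The same then holds for $\Spec G$, which is birational to $\Proj G\times\AA^1$.

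By (ii), there is a transcendence basis $x_1,\ldots,x_{n-1}\in G$ over $\kappa$ such that $B_j$ is algebraic over $\kappa(x_1,\ldots,x_{r_j})$ for each $j$.
Take a smooth $\kappa$-point $z$ at which the $y_i:=x_i-x_i(z)$ are local coordinates.
Let $w$ be the monomial valuation at $z$ with $w(y_i)=s_i$. Then $A(w)=s$.

The derivations $\partial/\partial y_i$ with $i>r_j$ kill $B_j$.
Thus the Taylor series of the elements of $W_j$ involve only $y_1,\ldots,y_{r_j}$.
Write $r=r_j$.
The number of monomials in these variables of weight at most $\tau$ does not exceed $(\tau+s)^r/(r!\,s_1\cdots s_r)$, and each coefficient lies in a $K$-space of dimension $N$.
Hence the values $\tau_1\le\cdots\le\tau_{\rho_j}$ of $w$ on an adapted $K$-basis of $W_j$ satisfy
$$
\tau_i\ge\left(\frac{r!\,s_1\cdots s_r\,i}{N}\right)^{1/r}-s.
$$
Their mean is therefore at least $m_j$.

Now choose a $K$-basis of each $W_j$ adapted both to $w$ and to the increasing filtration by degree, and let $D_j$ be its basis type divisor.
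Then $D:=\sum_j\lambda_jD_j$ satisfies $w(D)\ge\sum_j\lambda_jm_j$.
So it suffices to show that $D$ is lc at $z$.

Write a basis element as $\sigma=\sum_{i\le m}\sigma^{(i)}$ with $\sigma^{(i)}\in G_i$ and $\sigma^{(m)}\neq0$, and replace it by $\sum_it^{m-i}\sigma^{(i)}$.
This defines a divisor $\mathcal D$ on $\Spec G\times\AA^1$.
The top components $\sigma^{(m)}$ form homogeneous bases of the $W_j$, so the fiber of $\mathcal D$ at $t=0$ is lc by (iii).
By inversion of adjunction \cite[Theorem~5.50]{KM}, $\mathcal D$ is lc near this fiber.
The closure of the curve $\{(t\cdot z,t)\mid t\ne0\}$ meets the fiber at the vertex, so $\mathcal D$ is lc at the generic point of this curve.
Over $t\neq0$, the $\Gm$-action identifies $\mathcal D$ with $D\times\Gm$ and the curve with $\{z\}\times\Gm$.
Hence $D$ is lc at $z$.
\end{proof}

\subsection{The estimate along the curve}

We use the canonical bundle formula in the following form (\cite[Theorem~2]{Kaw98}, \cite[Theorem~0.1]{Amb}).

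\begin{theorem}\label{cbf}
Let $f\colon E\to T$ be a surjective morphism with connected fibers from a smooth projective variety to a smooth curve.
Let $\Delta$ be a $\Q$-divisor on $E$ with $K_E+\Delta\sim_\Q f^*Q$.
Assume that $(E,\Delta)$ is sub-klt over the generic point of $T$, and that $f_*\O_E(-\lfloor\Delta\rfloor)$ has rank one after crepant pull-back to a log resolution.
For $y\in T$, put
$$
b_y:=1-\sup\{t\mid(E,\Delta+tf^*y)\text{ is sub-lc over }y\}.
$$
Then $\deg Q\ge2g(T)-2+\sum_yb_y$.
\end{theorem}

\begin{proposition}\label{lower}
We have $\nu(C)\le\sum_j\lambda_j(\LL_jC-N\mu_j)$.
\end{proposition}

\begin{proof}
Let $\phi\colon Y\to X$ be a resolution on which $E$ is a smooth divisor, and $f\colon E\to\widetilde C$ the induced morphism.

We first choose an auxiliary divisor.
Take $m>0$ such that $G_m$ has no common zero outside the vertex.
Take an ample line bundle on $X$ whose twist by the ideal sheaf $\{v\ge m\}$ is globally generated, and general sections $\tau_1,\ldots,\tau_b$ of this twist with $b\gg0$.
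Put $\Gamma:=\frac{A(v)}{mb}\sum_i\dv(\tau_i)$.
Then $v(\Gamma)=A(v)$, and $\ini_v\Gamma$ is klt outside the vertex by Bertini's theorem.

Through $\widetilde V_j\cong V_{Z_j}$, the valuation $v$ defines a filtration of $\V_j$ by subbundles $\V_j^{\ge m}$.
We split each quotient $\V_j^{\ge m}/\V_j^{\ge m+1}$ into line bundles on $\PP^1$.
This gives line bundles $\O(h_{ji})$ in degrees $m_{ji}$, for $1\le i\le\rho_j$, with $\sum_ih_{ji}=\rho_j\mu_j$.

Let $x\in C$ be a closed point.
Lift a generator of $\O(h_{ji})$ at $\pi(x)$ to a local section of $\V_j^{\ge m_{ji}}$.
Using a trivialization of $\LL_j$ at $x$, regard it as an element of $\O_{Z_j,x}$, and lift it further to $\sigma_{ji}\in\O_{X,x}$.
Modulo $I_{Z_j}$, this function is a unit of $R$ times an element of $\widetilde V_j$.
By (i), we have $v(\sigma_{ji})=m_{ji}$, and up to factors in $\kappa^*$ the $\ini_v\sigma_{ji}$ form a homogeneous basis of $W_j$.
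For a rational number $0<\varepsilon<1$, define a divisor near $x$ by
$$
D_x:=(1-\varepsilon)\sum_{j,i}\frac{\lambda_j}{\rho_j}\dv(\sigma_{ji})+\varepsilon\Gamma.
$$
By (iv) we have $v(D_x)=A(v)$. So we can write
$$
K_Y+E+\Delta_x=\phi^*(K_X+D_x),\qquad E\not\subset\Supp\Delta_x.
$$

The divisors $D_x$ need not glue, but the $\Delta_x|_E$ do.
Indeed, by (i), a change of the lifts alters $\sigma_{ji}$ by a function of value greater than $m_{ji}$.
A change of the generator or of the trivialization multiplies its leading coefficient along $E$ by the pull-back of the corresponding transition function on $C$.
Hence these leading coefficients define a global section of
$$
f^*\bigl(\LL_j\otimes\pi^*\O(-h_{ji})\bigr)\otimes\O_E(-m_{ji}E),
$$
whose zero divisor is locally $(\phi^*\dv(\sigma_{ji})-m_{ji}E)|_E$.
We obtain a $\Q$-divisor $\Delta$ on $E$ with $K_E+\Delta\sim_\Q f^*Q$, where
\begin{equation}\label{degQ}
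\deg Q=K_XC+(1-\varepsilon)\sum_j\lambda_j(\LL_jC-N\mu_j)+\varepsilon\,\Gamma C.
\end{equation}
By (iii) and the choice of $\Gamma$, the divisor $\ini_vD_x$ is klt outside the vertex.
Thus $(E,\Delta)$ is sub-klt over $\eta$ by Lemma~\ref{residue}~(2).

It remains to check the other assumptions of Theorem~\ref{cbf} and to bound the $b_y$.
Fix $x\in C$.
Further blow-ups do not change the $b_y$, so we may assume that $\phi$ is a log resolution of $(X,D_x)$ near $x$.
The relative Kawamata--Viehweg vanishing theorem gives $R^1\phi_*\O_Y(-E-\lfloor\Delta_x\rfloor)=0$.
Hence the restriction of functions
$$
\phi_*\O_Y(-\lfloor\Delta_x\rfloor)\longrightarrow\mathcal F:=f_*\O_E(-\lfloor\Delta\rfloor)
$$
is surjective near $x$, where we view $\mathcal F$ as a sheaf on $C$.
The left hand side is contained in $\O_X$ because $D_x$ is effective.
So $\mathcal F\subset\O_C$.
On the other hand, $\mathcal F$ contains $f_*\O_E$ at $\eta$.
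It follows that $f$ has connected fibers and that $\mathcal F$ has rank one.

Moreover, $\mathcal F$ is an $\O_{\widetilde C}$-module, so it is contained in the conductor ideal.
Let $y\in\widetilde C$ lie over $x$.
Since $-\lfloor b_y\rfloor<1-b_y$, the coefficients of $\Delta-\lfloor b_y\rfloor f^*y$ are less than $1$ near $f^{-1}(y)$.
This means that $\mathcal F_y$ contains the functions of order $\lfloor b_y\rfloor$.
Hence $b_y\ge\ord_y\mathfrak c$ for every $y\in\widetilde C$.
Theorem~\ref{cbf} now gives $\deg Q\ge2g(C)-2+\deg\mathfrak c$, and we let $\varepsilon\to0$ in \eqref{degQ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{lower}, Lemma~\ref{choice} and Proposition~\ref{upper},
\[
\nu(C)\le\sum_j\lambda_j(\LL_jC-N\mu_j)\le\sum_j\lambda_jm_j\le s.\qedhere
\]
\end{proof}

\section{Halphen-type theorems}

The following implies Theorem~\ref{Introhal}.

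\begin{theorem}[Halphen-type theorem]\label{hal}
Let $X$ and $C$ be as in Theorem~\ref{main}, $L$ an ample Cartier divisor on $X$, and $\delta_1=d=LC$.
Assume that $L^iZ\ge\delta_i>0$ for all subvarieties $Z\supset C$ of dimension $i\ge2$. Then
$$
\nu(C)\le d\sum_{i=1}^{n-1}\frac{\delta_i}{\delta_{i+1}}.
$$
In particular, $\nu(C)\le d(d+n-2)$.
\end{theorem}

\begin{proof}
Put $s_i:=d\delta_i/\delta_{i+1}$.
Then $s_1\cdots s_r=d^{r+1}/\delta_{r+1}$, so \eqref{hyp} holds.
For the last assertion, take $\delta_2=\cdots=\delta_n=1$.
\end{proof}

\begin{proposition}\label{ci}
Assume that $X$ is smooth and that $C$ is the scheme-theoretic intersection of $H_i\in|a_iL|$, where $1\le a_1\le\cdots\le a_{n-1}$.
Then the numbers $\delta_i:=a_1\cdots a_{n-i}L^n$ satisfy the assumption of Theorem~\ref{hal}, and its first inequality is an equality.
\end{proposition}

\begin{proof}
We have $\delta_1=d$.
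Let $Z\supset C$ have dimension $i\ge2$.
Since $H_1\cap\cdots\cap H_{n-i+1}$ has dimension $i-1$ along $C$, some $H_l$ with $l\le n-i+1$ does not contain $Z$.
Let $Z'$ be a component of $Z\cap H_l$ containing $C$.
By induction on $i$, we get
$$
a_{n-i+1}L^iZ\ge a_lL^iZ\ge L^{i-1}Z'\ge\delta_{i-1},
$$
that is, $L^iZ\ge\delta_i$.
Finally, $\nu(C)=d\sum_ia_i$ and $\delta_i/\delta_{i+1}=a_{n-i}$.
\end{proof}

\begin{remark}
If $C$ is not Gorenstein, Theorem~\ref{hal} still bounds the arithmetic genus, in the weaker form $p_a(C)+g(C)-2\le K_XC+d(d+n-2)$.
\end{remark}

\section{Extension theorems}

Let $X$, $L$, $C$, $d$, $\varphi$, $B$ and $k$ be as in Theorem~\ref{extI}.
Let $C'\subset X\times B$ be the graph of $\varphi$, that is, the image of $\widetilde C$.
By the Hurwitz formula,
\begin{equation}\label{graph}
\nu(C')\ge R_\varphi-K_XC.
\end{equation}
Let $F$ be the class of a fiber of $X\times B\to B$.
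Put $\gamma_r:=(1+1/r)^r$, so that $2=\gamma_1<\gamma_2<\cdots<3$.

\begin{lemma}\label{fibervol}
Let $Z\supset C'$ be a subvariety of dimension $r+1\ge2$, and $e(Z):=L^rFZ\ge1$ the degree of the fibers of $Z\to B$.
Then $\vol_Z(C')^r\le\gamma_r\,kd^r/e(Z)$.
\end{lemma}

\begin{proof}
For $t>0$, the class $L+tF$ is ample, $(L+tF)C'=d+tk$ and $(L+tF)^{r+1}Z\ge(r+1)t\,e(Z)$.
Take $t=d/(rk)$.
\end{proof}

\subsection{Proof of Theorem~\ref{extI}}

We apply Theorem~\ref{main} to $C'$ in the $(n+1)$-fold $X\times B$.
We use the inequality $\sum(x_i-1)\le\prod x_i-1$, valid for $x_i\ge1$.

For (1), put $s_1:=2kd$ and $s_r:=d\gamma_r/\gamma_{r-1}$ for $2\le r\le n$.
Then $s_1\cdots s_r=\gamma_rkd^r$, so \eqref{hyp} holds by Lemma~\ref{fibervol}. Hence
$$
\nu(C')\le\bigl(2k+(n-1)+(\gamma_n/2-1)\bigr)d<(2k+n)d,
$$
and (1) follows from \eqref{graph}.

For (2), suppose that every surface $S\supset C'$ has $e(S)\ge e$.
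Put $s_1:=2kd/e$ and $s_2:=9ed/8$, and keep the other $s_r$.
The products $s_1\cdots s_r$ with $r\ge2$ are unchanged, so \eqref{hyp} still holds. Thus
$$
\nu(C')\le\left(\frac{2k}e+\frac{9e}8+(n-2)+\Bigl(\frac{\gamma_n}{\gamma_2}-1\Bigr)\right)d<\left(\frac{2k}e+\frac{9e}8+n-1\right)d,
$$
contrary to the assumption and \eqref{graph}.
So there is a surface $S\supset C'$ with $e(S)<e$.
It differs from $C\times B$, because $e(C\times B)=d\ge e$.
Hence its image in $X$ is a surface. \qed

\subsection{Proof of Theorem~\ref{extII}}

Here $B=\PP^1$ and $\nu(C')=d\sum_ia_i+2k$.
Let $\delta_i$ be as in Proposition~\ref{ci}, and put
$$
s_r:=a_{n-r}d\quad(r\le n-2),\qquad s_{n-1}:=a_1d/2,\qquad s_n:=2\gamma_nk.
$$
Then $s_1\cdots s_r=d^{r+1}/\delta_{r+1}$ for $r\le n-2$, and $s_1\cdots s_{n-1}=d^n/(2L^n)$.
Since $a_1d\ge8k$, we have $\sum_rs_r<\nu(C')$.
By Theorem~\ref{main}, some subvariety $Z\supset C'$ of dimension $r+1$ violates \eqref{hyp}.

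Suppose that $Z=Z_0\times\PP^1$.
Then $\vol_Z(C')^r\le\gamma_rkd^r/\delta_r$ by Lemma~\ref{fibervol} and Proposition~\ref{ci}.
This is at most $s_1\cdots s_r$, by $s_r\ge4k$ if $r<n$ and by the choice of $s_n$ if $r=n$.
So this case does not occur, and $Z$ is generically finite over its image in $X$, say of degree $b$.
Using the pull-back of $L$, we get $\vol_Z(C')^r\le d^{r+1}/(b\,\delta_{r+1})$.
This forces $r=n-1$ and $b=1$.

Thus $Z$ is the graph of a pencil on $X$ without fixed part, and $Z\sim M+F$ for a member $M$ of the pencil.
Note that $MC=(d/L^n)\,L^{n-1}M$.
Using $L+tF$ with $t=d/(nk)$, we obtain
$$
\frac{d^n}{2L^n}<\vol_Z(C')^{n-1}\le\frac{\gamma_nd^n}{L^n(1+MC/k)}.
$$
Hence $MC<5k$.
If a member of the pencil contained $C$, then Proposition~\ref{ci} would give $L^{n-1}M\ge a_1L^n$, that is, $MC\ge a_1d\ge8k$.
So the pencil is defined at the generic point of $C$.
Since $C'\subset Z$, it restricts to $\varphi$. \qed

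\section{Applications}

\begin{example}
For $X=\PP^3$ and a curve lying on no surface of degree less than $\delta$, Theorem~\ref{Introhal} reads
$$
g\le\frac{d^2}{2\delta}+\frac{d(\delta-4)}2+1,
$$
which is Halphen's bound without its periodic correction term.
If $X$ is any smooth $n$-fold with $-K_X$ nef, then $g\le1+d(d+n-2)/2$ for every polarization.
\end{example}

\begin{example}\label{quadric}
By Theorem~\ref{extI}~(1), a curve whose normalization has gonality $k$ satisfies
$$
2g-2+2k<(K_X+(2k+n)L)C.
$$
Thus the genus of curves of bounded gonality grows at most linearly with the degree.
Let $C$ be a smooth curve of type $(k,d-k)$ on a smooth quadric surface in $\PP^n$, and $\varphi$ the projection of degree $k$. Then
$$
R_\varphi-K_{\PP^n}C=(2k+n-1)d-2k(k-1).
$$
Letting $d\to\infty$, we see that the coefficient $2k+n$ cannot be lowered below $2k+n-1$.
For $k\ge3$ and $d\gg0$, Theorem~\ref{extI}~(2) applies with $e=2$, and shows that the fibers of $\varphi$ lie on a family of lines.
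\end{example}

\begin{example}
Ottem \cite{Ott} proved that a curve with ample normal bundle has a big class.
Suppose only that $\nu(C)>0$.
The class of $C$ need not be big on $X$, as a line in a fiber of $\PP^2\times\PP^1\to\PP^1$ shows.
Theorem~\ref{main} with all the $s_i$ equal gives
$$
\sup_{Z\supsetneq C}\vol_Z(C)\ge\frac{\nu(C)}{n-1}.
$$
So $C$ has positive volume on some subvariety, with an explicit lower bound.
\end{example}

\appendix

\section{Degenerations by valuations}

Let $S$ be a klt local domain essentially of finite type over $\C$, and $\theta$ a generator of $\omega_S^{[l]}$, where $l$ is sufficiently divisible.
Let $v$ be a non-trivial $\Z$-valued valuation, non-negative on $S$, such that $\bigoplus_{m\ge0}\mathfrak a_m(v)$ is finitely generated. Put
$$
\mathcal S:=\Spec\bigoplus_{m\in\Z}\mathfrak a_m(v)t^{-m}.
$$
This scheme is normal, and the birational morphism $\mathcal S\to\Spec S\times\AA^1$ is an isomorphism over $t\ne0$.
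The fiber $\mathcal S_0=\{t=0\}=\Spec\gr_vS$ is a prime divisor.
Its valuation is the monomial extension of $v$ with value $1$ on $t$.
In particular, $v$ is a multiple of $\ord_E$ for a prime divisor $E$ over $S$.

For $D=\sum c_i\dv(f_i)$, put $\mathcal D:=\sum c_i\dv(f_it^{-v(f_i)})$ and
$\Omega_D:=\theta\,(dt/t)^l/\prod f_i^{lc_i}$.
Then $\mathcal D|_{\mathcal S_0}=\ini_vD$, and on $\mathcal S$ we have
\begin{equation}\label{form}
-\tfrac1l\dv(\Omega_D)=(1-A(v)+v(D))\,\mathcal S_0+\mathcal D.
\end{equation}
Taking $D=0$, we see that $K_{\mathcal S}$ is $\Q$-Cartier.

\begin{lemma}\label{residue}
Assume that $v$ is special, and put $G:=\gr_vS$.

\smallskip\noindent
$(1)$ The residue of $t^{-lA(v)}\Omega_0$ along $\mathcal S_0$ is a homogeneous generator of $\omega_G^{[l]}$ of degree $lA(v)$.
The valuation defined by the grading of $G$ has log discrepancy $A(v)$.

\smallskip\noindent
$(2)$ Assume that $v=\ord_E$, that $v(D)=A(v)$, and that $(\Spec G,\ini_vD)$ is klt outside the zero locus of $G_{>0}$.
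On a resolution $\phi\colon Y\to\Spec S$ containing $E$ as a smooth divisor, write $K_Y+E+\Delta=\phi^*(K_S+D)$.
Then $(E,\Delta|_E)$ is sub-klt.
\end{lemma}

\begin{proof}
Since $\mathcal S_0$ is a normal Cartier divisor, $\mathcal S$ is regular at the codimension one points of $\mathcal S_0$.
So the residue in (1) is a generator by \eqref{form}, and its degree is $lA(v)$ because $t$ has degree $-1$.
The log discrepancy of the grading valuation is $1/l$ times the degree of such a generator. This proves (1).

For (2), the fraction field of $G$ is $\C(E)(u)$, where $u$ is the initial form of a local equation of $E$.
The residue of $\Omega_D$ along $\mathcal S_0$ has divisor $-l\ini_vD$.
It equals $\pm\Omega_E\,(du/u)^l$, where $\Omega_E$ is the residue of $\theta/\prod f_i^{lc_i}$ along $E$, and $\dv(\Omega_E)=-l\Delta|_E$.
Let $F$ be a prime divisor over $E$. For $\tau\in\Q$, put
$$
w\Bigl(\sum_me_mu^m\Bigr):=\min_m(\ord_Fe_m+m\tau),\qquad e_m\in\C(E).
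$$
The log discrepancy of $w$ with respect to $\Omega_E\,(du/u)^l$ is that of $F$ with respect to $(E,\Delta|_E)$.
Choose $\tau$ so that the minimum of $w$ on a finite set of homogeneous generators of $G_{>0}$ is zero.
Then $w$ has a center on $\Spec G$ outside the zero locus of $G_{>0}$, so this log discrepancy is positive.
\end{proof}

\begin{lemma}\label{special}
Let $D$ be an effective $\Q$-Cartier divisor such that $(\Spec S,D)$ is lc and not klt.
Then $D$ has a special lc place $v$ whose center is the minimal lc center.
Moreover, $(\Spec\gr_vS,\ini_vD')$ is lc for every effective lc $\Q$-Cartier divisor $D'$ with $v(D')=A(v)$.
\end{lemma}

\begin{proof}
By tie-breaking \cite[Proposition~8.7.1]{Kol07}, a small perturbation $\Gamma$ of $D$ is effective and lc and has exactly one lc place $v=\ord_E$.
This is an lc place of $D$ over the minimal lc center.
By \cite[Corollaries~1.4.3 and 1.3.2]{BCHM}, applied to $(1-\varepsilon)\Gamma$, the divisor $E$ can be extracted and $\bigoplus_m\mathfrak a_m(v)$ is finitely generated.

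Let $D'$ be as in the statement.
By \eqref{form}, the pair $(\mathcal S,\mathcal S_0+\mathcal D')$ is the crepant pull-back of $(\Spec S\times\AA^1,D'\times\AA^1+\{t=0\})$. Hence it is lc.

For $D'=\Gamma$, the lc places of the latter pair are the monomial combinations $\alpha v+\beta\ord_t$ with $\alpha,\beta\ge0$.
Such a valuation takes the value $(\alpha-\beta)v(f)$ on $ft^{-v(f)}$.
So it has a center on $\mathcal S$ only if $\alpha\ge\beta$, and it is positive on $\mathcal D'$ if $\alpha>\beta$.
Therefore $\mathcal S_0$ is the only lc place of $(\mathcal S,\mathcal S_0)$, that is, this pair is plt.
By adjunction \cite[5.50, 5.51]{KM}, $\mathcal S_0$ is normal and klt, so $v$ is special.
Adjunction for $(\mathcal S,\mathcal S_0+\mathcal D')$ gives the last assertion.
\end{proof}

\begin{lemma}\label{compose}
Let $v$ be a special valuation on $S$, possibly trivial, and $G:=\gr_vS$.
Let $v'$ be a non-trivial $\Gm$-invariant special valuation on the localization of $G$ at its homogeneous maximal ideal, and $G':=\gr_{v'}G$.
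Let $\Phi\subset S\setminus\{0\}$ be a finite set.
Then for $M\gg0$ there is a special valuation $v_M$ on $S$ with the following properties.

\smallskip\noindent
$(1)$ $\gr_{v_M}S\cong G'$, where bidegree $(m,m')$ corresponds to degree $Mm+m'$.

\smallskip\noindent
$(2)$ $\ini_{v_M}f=\ini_{v'}\ini_vf$ for all $f\in\Phi$.

\smallskip\noindent
$(3)$ $A(v_M)=MA(v)+A(v')$.
\end{lemma}

\begin{proof}
The function $\val(f):=(v(f),v'(\ini_vf))$ is a valuation with values in the lexicographically ordered group $\Z^2$, and its graded ring is $G'$.
By finite generation, there are finitely many elements of $S$ of positive value such that each $\mathfrak a_m(v)$ is generated by monomials in them.
The same holds for $v'$ on $G$, with homogeneous elements, because the ideals $\mathfrak a_m(v')$ are homogeneous.
Let $f_1,\ldots,f_b\in S$ consist of the former elements and of lifts of the latter.

If $\val(f)\ge(m,m')$, we first expand the class of $f$ in $G_m$, and then expand the remainder, which lies in $\mathfrak a_{m+1}(v)$.
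This expresses $f$ as a finite $S$-linear combination of monomials $f^\alpha$ with $\val(f^\alpha)\ge(m,m')$.

Give bidegree $(m,m')$ the weight $Mm+m'$.
Let $J_i$ be the ideal generated by the monomials $f^\alpha$ of weight at least $i$.
Then $S/J_1=G'_{0,0}$, and both $G'$ and $\gr_JS$ are quotients of $G'_{0,0}[T_1,\ldots,T_b]$.
Take finitely many bihomogeneous generators of the ideal of relations of $G'$, and lift their coefficients to $S$.
If $P$ is one of them, of bidegree $\beta$, then $P(f_1,\ldots,f_b)$ is a combination of finitely many monomials with $\val>\beta$.
For $M\gg0$, these monomials have greater weight than $\beta$.
Hence the relations of $G'$ hold in $\gr_JS$, and we get a graded surjection $G'\to\gr_JS$.

Both rings have dimension $\dim S$, since passing to the graded ring of a finitely generated filtration preserves the dimension.
As $G'$ is a domain, the surjection is an isomorphism.
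The filtration $J$ is separated by Krull's theorem, so its order function $v_M$ is a valuation.
It is special and satisfies (1).
Applying the same expansion to the elements of $\Phi$ gives (2) for $M\gg0$.

Using Lemma~\ref{residue}~(1) for $v$ and then for $v'$, we obtain a generator of $\omega_{G'}^{[l]}$ of bidegree $(lA(v),lA(v'))$.
The same lemma for $v_M$ gives a generator of degree $lA(v_M)$.
They differ by a unit of $G'$, which has degree zero. This proves (3).
\end{proof}

\end{document}
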